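\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def \R {\mathbb{R}}
\def \Z {\mathbb{Z}}
\def \F {\mathbb{F}}
\def \E {\mathbb{E}}
\def \P {\mathbb{P}}
\def \e {\varepsilon}
\def \D {\Delta}
\def \etc {,\ldots,}
\def \Span {\operatorname{span}}
\newcommand{\pr}[2]{\langle {#1},{#2} \rangle}

\begin{document}

\title[Singularity of sign matrices and row products]
{Singularity of random sign matrices and of their row products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $n\times n$ matrix with independent uniform $\pm1$ entries is singular with probability $(2n^2+O(n))2^{-n}$. This confirms the conjecture that singularity is almost always caused by two rows or two columns which agree up to sign. The method extends to row products. For every fixed $K$, the square matrix formed by the entry-wise products of at most $K$ rows of a random sign matrix with $d$ rows is singular with probability $2^{-(1+o(1))d}$, as conjectured by Luh. As an application, we determine the number of linear threshold functions up to a constant factor.
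\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the probability that a square matrix built from random signs fails to be invertible. The matrices we consider are the row products which describe contingency tables.

\begin{definition}
Let $\D$ be a $d\times n$ matrix and let $K\ge1$. Denote by $\D^{(K)}$ the matrix whose rows are the entry-wise products of at most $K$ distinct rows of $\D$, the empty product being a row of ones. It has $n$ columns and
\[
 N=\binom{d}{\le K}:=\sum_{i=0}^K\binom di
\]
rows. A \emph{random sign matrix}, or vector, is one whose entries are independent and uniformly distributed on $\{-1,1\}$.
\end{definition}

Rudelson \cite{R} showed that for fixed $K$ a row product of random matrices is well conditioned with probability $1-Ce^{-cd}$, provided that $n\le cd^K/\log_{(q)}d$, where $\log_{(q)}$ is any fixed iterate of the logarithm. He also observed that an exponential bound is the best possible, since a single column can degenerate. This raises a sharper question. Is a local accident of this kind the main reason for the loss of rank, even when the matrix is square?

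For $K=1$ this is a classical problem. After multiplying its columns by random signs, a square matrix $\D^{(1)}$ becomes an $n\times n$ random sign matrix. Denote by $P_n$ the probability that it is singular. Two rows or two columns agree up to sign with probability $(2+o(1))n^22^{-n}$, and it is a long-standing conjecture that $P_n$ has the same asymptotics; see \cite{O,KKS}.

Koml\'os \cite{Ko} proved that $P_n\to0$, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} obtained the first exponential bound. The base of the exponent was lowered to $3/4$ by Tao and Vu \cite{TV} and to $1/\sqrt2$ by Bourgain, Vu and Wood \cite{BVW}. Tikhomirov \cite{T} then proved that $P_n=(1/2+o(1))^n$. The corresponding exact asymptotics were found for sparse Bernoulli matrices by Litvak and Tikhomirov \cite{LT}, and by Jain, Sah and Sawhney \cite{JSS} for every finitely supported distribution which is \emph{not} uniform on its support. These results leave out the case of uniform signs. Our main theorem settles it.

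\begin{theorem}\label{t: sign}
An $n\times n$ random sign matrix is singular with probability
\[
 P_n=\big(2n^2+O(n)\big)\,2^{-n}.
\]
\end{theorem}

The geometric fact behind this theorem is that a hyperplane through random vertices of the cube meets few other vertices.

\begin{theorem}\label{t: span}
There is an absolute constant $C$ such that, with probability $1-O(n^22^{-n})$, the linear span of $n-1$ independent random sign vectors in $\R^n$ contains at most $Cn$ points of $\{-1,1\}^n$.
\end{theorem}

This is optimal up to the value of $C$, because the span contains the vectors themselves and their negatives.

For $K\ge2$ the rows of $\D^{(K)}$ are dependent, and much less was known. Abbe, Shpilka and Wigderson \cite{ASW} proved that $(1-o(1))N$ columns are linearly independent with high probability. Answering a question of Baldi and Vershynin, Luh \cite{Luh} recently showed that the square matrix is singular with probability $O(d^{-1/2}\log^{C}d)$. He conjectured that the true probability is $2^{-d+o(d)}$. We prove this conjecture.

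\begin{theorem}\label{t: row}
Fix $K\ge2$, put $N=\binom d{\le K}$, and let $\D$ be a $d\times N$ random sign matrix. Then, as $d\to\infty$,
\[
 \P\big(\D^{(K)}\text{ is singular}\big)=2^{-(1+o(1))d}.
\]
\end{theorem}

For $K\ge2$ we determine only the exponential rate, and not the polynomial factor in front of it. Our method is arithmetic, and it gives no estimate of the smallest singular value. We also mention that a proof of the conjecture on $P_n$, together with the asymptotic number of threshold functions, was announced by Irmatov \cite{I}. The later literature \cite{JSS,Luh} continues to treat the conjecture as open, and we make no use of \cite{I}.

Section \ref{s: applications} presents two applications. Section \ref{s: notation} collects notation and auxiliary facts, and Section \ref{s: outline} describes the argument. In Section \ref{s: chaining} we reduce the problem to counting kernel vectors of a tall matrix modulo powers of $3$. This count is carried out in Section \ref{s: tall}. Theorems \ref{t: sign} and \ref{t: span} are proved in Section \ref{s: sign}, and Theorem \ref{t: row} in Section \ref{s: row}.

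\section{Contingency tables and threshold functions}\label{s: applications}

Consider a database with $n$ records, $d$ public binary attributes and one sensitive numerical attribute $z\in\R^n$. Encode the public attributes by a sign matrix $\D$. Suppose that for each set of at most $K$ public attributes we release the sum of $z$ over the records having all of them. By inclusion--exclusion, this is equivalent to releasing $\D^{(K)}z$. If $\D$ is random and $2\le n\le N$, Theorems \ref{t: sign} and \ref{t: row} show that the map $z\mapsto\D^{(K)}z$ fails to be injective with probability $2^{-(1+o(1))d}$. On the exponential scale, the table conceals something only as often as two records have the same public attributes.

Our second application concerns the number $T(n)$ of functions $\{-1,1\}^n\to\{-1,1\}$ of the form $\operatorname{sign}(\pr ax+b)$. It was determined up to a factor $e^{O(n)}$ in \cite{KKS}.

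\begin{corollary}
There are absolute constants $c,C>0$ such that
\[
 c\,\frac{2^{n^2}}{n!}\le T(n)\le C\,\frac{2^{n^2}}{n!}.
\]
\end{corollary}

\begin{proof}
Let $\mathcal V=\{1\}\times\{-1,1\}^n$. Then $T(n)$ is the number of regions cut out in $\R^{n+1}$ by the hyperplanes $x^\perp$, $x\in\mathcal V$. Schl\"afli's bound $T(n)\le2\binom{2^n-1}{\le n}$ gives the upper estimate.

For the lower estimate we use the theorems of Whitney and Zaslavsky; see \cite{S}. For any ordering of $\mathcal V$, the number of regions equals the number of linearly independent sets $I\subset\mathcal V$ with the following property: no $x\in(\mathcal V\cap\Span I)\setminus I$ precedes all the elements which occur in its expansion in the basis $I$.

Let $I$ consist of $n$ random elements of $\mathcal V$. Up to sign, they are random sign vectors. By Theorems \ref{t: sign} and \ref{t: span}, with probability $1-o(1)$ they are independent and their span contains $O(n)$ elements of $\mathcal V$.

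With probability $1-o(1)$, each of the expansions above also has more than $n/100$ terms. Indeed, a shorter one gives a relation with coprime integer coefficients. Reducing it modulo $3$, we find a combination of $s$ elements of $I$, with $2\le s\le n/100$ and non-zero coefficients in $\F_3$, which is either zero or has no zero coordinate. By \eqref{e: mod3} and \eqref{e: sparse count} below, this has probability at most $1.07^n\big(2^{-n}+(3/4)^n\big)$.

Thus $(1-o(1))2^{n^2}/n!$ sets $I$ have all these properties. Fix one, and order $\mathcal V$ by independent uniform labels in $[0,1]$. Given the labels of $I$, the required conditions for different $x$ are independent, and their conditional probabilities are decreasing functions of these labels. Each condition has unconditional probability at least $1-100/n$. By Harris' inequality, they all hold with probability at least $(1-100/n)^{O(n)}\ge c$. Averaging over the ordering completes the proof.
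\end{proof}

\section{Notation and preliminary results}\label{s: notation}

Throughout the paper $q$, $M$ and $Q$ are powers of $3$. We write $\Z_q=\Z/q\Z$, $\F_3=\Z_3$ and $e_q(a)=\exp(2\pi ia/q)$. The \emph{order} of $\xi\in\Z_q$ is its additive order. An integer vector is \emph{primitive} if its coordinates are coprime; such a vector is non-zero modulo $3$. The dimensions are always assumed to be sufficiently large.

For an integer matrix $Y$ with $t$ columns, $\ker_qY\subset\Z_q^t$ is its kernel modulo $q$. For a subgroup $L\subset\Z_q^t$ put
\[
 W(L)=\{a\in\F_3^t:\ (q/3)a\in L\}.
\]
Then $W(\ker_qY)=\ker_3Y$. The group $L$ is a direct sum of $\dim W(L)$ cyclic groups, so
\begin{equation}\label{e: size}
 |\ker_qY|\le q^{\dim\ker_3Y}.
\end{equation}
Any family of vectors in $\Z_q^t$ contains at most $t$ vectors which generate the same subgroup $H$. Indeed, $\dim H/3H\le t$, and vectors spanning $H/3H$ generate $H$.

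We need a Littlewood--Offord inequality. Its proof is the standard combination of Fourier inversion and H\"older's inequality; compare \cite{H}.

\begin{lemma}\label{l: LO}
Let $w_1\etc w_t\in\Z_q^D$. Assume that there are $u$ disjoint sets of indices, each of which labels $r$ vectors linearly independent modulo $3$. Let $\xi_1\etc\xi_t\in\Z_q$ have order at least $M$, and let $y\in\{-1,1\}^t$ be a random sign vector. Then for any $z\in\Z_q^D$,
\[
 \P\Big(\sum_{l=1}^t y_l\xi_lw_l=z\Big)\le\Big(\frac1M+\frac1{\sqrt u}\Big)^r.
\]
\end{lemma}

\begin{proof}
Let $B_1\etc B_u$ be the sets of indices, and let $\theta$ be uniform in $\Z_q^D$. The probability is at most
\[
 \E\prod_{l=1}^t\Big|\cos\frac{2\pi\xi_l\pr\theta{w_l}}q\Big|
 \le\prod_{a=1}^u\Big(\E\prod_{l\in B_a}\Big|\cos\frac{2\pi\xi_l\pr\theta{w_l}}q\Big|^u\Big)^{1/u}.
\]
For $l\in B_a$ the variables $\pr\theta{w_l}$ are independent and uniform in $\Z_q$. If $\xi_l$ has order $m$, then $m$ is odd, and the corresponding factor has expectation
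\[
 \frac1m\sum_{|b|<m/2}\cos^u\frac{\pi b}m
 \le\frac1m+2\int_0^\infty e^{-u\pi^2x^2/2}\,dx\le\frac1m+\frac1{\sqrt u}.\qedhere
\]
\end{proof}

If $a\in\F_3^n$ has $s$ non-zero coordinates and $X$ is a random sign vector, then
\begin{equation}\label{e: mod3}
 \P(\pr aX=0)=\tfrac13\big(1+2(-\tfrac12)^s\big).
\end{equation}
This equals $0$ for $s=1$ and $1/2$ for $s=2$, and it lies in $[1/4,3/8]$ for $s\ge3$. Call $a\in\F_3^n$ \emph{sparse} if $1\le s\le n/100$. The number of sparse vectors is at most
\begin{equation}\label{e: sparse count}
 \sum_{s\le n/100}\binom ns2^s\le1.07^n.
\end{equation}
Up to sign, there are $n(n-1)$ vectors with $s=2$. The union bound therefore gives the following.

\begin{lemma}\label{l: sparse}
The probability that some sparse vector is orthogonal modulo $3$ to $h$ independent random sign vectors in $\R^n$ is at most
$n(n-1)2^{-h}+1.07^n(3/8)^h$.
\end{lemma}

\section{Outline of the proof}\label{s: outline}

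Let $v$ be a primitive vector orthogonal to all but the last column of the matrix. We have to bound the probability $\rho(v)$ that the last column is orthogonal to $v$ as well. Following \cite{KKS,RV}, we remove the sparse vectors first. They are responsible for the main term in Theorem \ref{t: sign}.

For the other vectors we use the scheme which Tikhomirov \cite{T} calls inversion of randomness. One locates the first scale at which $\pr vX$ is too concentrated, and shows that a \emph{randomly chosen} $v$ is extremely unlikely to behave in this way at that scale. In \cite{T,JSS} the scales are lengths of intervals. For uniform signs that argument stops at the scale $2^{-(1-\e)n}$, while we must reach $Cn2^{-n}$.

Our scales are the moduli $3,9,27,\ldots$. Counting modulo a prime is a familiar device in this subject \cite{TV,FJLS}. With a chain of moduli, the inversion of randomness follows from a moment identity. The $t$-th moment of the high frequency part of the concentration function equals the expected number of vectors in the kernel of an $n\times t$ sign matrix whose coordinates all have large order. We take $t$ to be a small fraction of $n$, so this matrix is tall.

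A kernel of dimension $j$ modulo $3$ contributes up to $q^j$ vectors, and $q$ is as large as $2^n/(Cn)$. Hence we need the probability of such a kernel with the exact exponent $2^{-jn}$. It comes from a stability version of Odlyzko's observation \cite{O} that $j$ independent linear equations hold for a random sign vector with probability at most $2^{-j}$. This is Lemma \ref{l: structure}, the main step of the proof. It was suggested by the extremal theorem of Kupavskii and Weltge \cite{KW} on binary scalar products, although we do not use their result.

\section{Chaining over powers of three}\label{s: chaining}

In this section $X$ is an arbitrary random vector in $\Z^N$, and $X_1,X_2,\ldots$ are its independent copies. For $v\in\Z^N$ set
\[
 \rho(v)=\P(\pr vX=0),\qquad \rho_q(v)=\P(\pr vX\equiv0\bmod q).
\]
Then $\rho(v)\le\rho_{3q}(v)\le\rho_q(v)$, and $\rho_q(v)$ depends only on $v$ modulo $q$. Given $M$ and an even number $t$, call $\xi\in\Z_q^t$ \emph{high} if all its coordinates have order greater than $M$. Define
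\[
 \Sigma_q=\E\,\Big|\Big\{\xi\in\Z_q^t:\ \xi\text{ is high and }\sum_{l=1}^t\xi_lX_l\equiv0\bmod q\Big\}\Big|.
\]

\begin{proposition}\label{p: chaining}
Let $M<Q$. The probability that there exists $v\in\Z^N$ orthogonal to $X_1\etc X_{N-1}$ with
\[
 \rho_M(v)\le2/M\qquad\text{and}\qquad\rho(v)>3/Q
\]
is at most $Q\,9^N\max_{M<q\le Q}\Sigma_q$.
\end{proposition}

\begin{proof}
For $q>M$ and $v\in\Z_q^N$, Fourier inversion gives
\[
 F_q(v):=q\rho_q(v)-M\rho_M(v)=\sum_{\xi}\E\,e_q(\xi\pr vX),
\]
where the sum is over all $\xi\in\Z_q$ of order greater than $M$. Expanding the $t$-th power and averaging over $v$, we obtain
\[
 q^{-N}\sum_{v\in\Z_q^N}F_q(v)^t
 =\sum_{\xi\text{ high}}\P\Big(\sum_{l=1}^t\xi_lX_l\equiv0\bmod q\Big)=\Sigma_q .
\]
Since $F_q$ is real and $t$ is even, at most $q^N\Sigma_q$ vectors $v\in\Z_q^N$ satisfy $F_q(v)>1$.

Let $v$ be as in the statement, and let $q$ be the smallest power of $3$ exceeding $M$ for which $\rho_q(v)>3/q$. Then $q\le Q$ and $F_q(v)>1$. By minimality, $\rho_q(v)\le\rho_{q/3}(v)\le9/q$. A fixed residue class with the last property is orthogonal modulo $q$ to $X_1\etc X_{N-1}$ with probability at most $(9/q)^{N-1}$. The probability in question is therefore at most
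\[
 \sum_{M<q\le Q}q^N\Sigma_q\,(9/q)^{N-1}\le Q\,9^N\max_{M<q\le Q}\Sigma_q.\qedhere
\]
\end{proof}

\section{Kernels of tall sign matrices}\label{s: tall}

\subsection{Subspaces annihilated by many sign vectors}

Let $y\in\{-1,1\}^t$ be a random sign vector, and let $W\subset\F_3^t$ be a subspace of dimension $j$. By Gaussian elimination there is a partition $\{1\etc t\}=P\cup F$ with $|P|=j$, and there are vectors $a_i\in\F_3^F$, $i\in P$, such that $y\perp W$ if and only if
\begin{equation}\label{e: system}
 y_i=\pr{a_i}{y_F}\quad\text{in }\F_3\qquad\text{for all }i\in P.
\end{equation}
Here $y_F$ is the restriction of $y$ to $F$. Fix such a description for each $W$. Clearly $\P(y\perp W)\le2^{-j}$. We show that this is nearly an equality only if, modulo a small subspace, each equation in \eqref{e: system} just copies one coordinate.

\begin{lemma}\label{l: structure}
For every $W$ there are an integer $m\ge0$ and a subspace $U\subset\F_3^F$ of dimension at most $3m$ such that
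\begin{enumerate}
\item $\P(y\perp W)\le2^{-j}(5/6)^m$;
\item each $a_i$ is the sum of an element of $U$ and a vector with at most one non-zero coordinate.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $R\subset P$ \emph{doubly independent} if the matrix with rows $a_i$, $i\in R$, has two invertible $|R|\times|R|$ submatrices on disjoint sets of columns $I',I''\subset F$. The empty set qualifies. Let $R$ be a largest doubly independent set, and put $m=|R|$.

Let $\theta$ be uniform in $\F_3^R$, and write $b=\sum_{i\in R}\theta_ia_i$. By Fourier inversion, the equations \eqref{e: system} with $i\in R$ hold with probability
\[
 \E\prod_{i\in R}\cos\frac{2\pi\theta_i}3\prod_{l\in F}\cos\frac{2\pi b_l}3 .
\]
Take absolute values and discard the factors with $l\notin I'\cup I''$. Each of the three vectors $\theta$, $b_{I'}$, $b_{I''}$ is uniform in $\F_3^m$. By H\"older's inequality, the probability is at most
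\[
 \Big(\frac13\sum_{s\in\F_3}\Big|\cos\frac{2\pi s}3\Big|^3\Big)^m=\Big(\frac5{12}\Big)^m.
\]
Given $y_F$ and $y_R$, the other $j-m$ equations hold with probability at most $2^{-(j-m)}$. This proves (1).

Let $U$ be spanned by the vectors $a_i$, $i\in R$, and the coordinate vectors indexed by $I'\cup I''$. Take $k\in P\setminus R$. Subtracting combinations of the $a_i$, $i\in R$, from $a_k$, we obtain a vector $a'$ vanishing on $I'$ and a vector $a''$ vanishing on $I''$.

Suppose that $a'_{l'}\ne0$ and $a''_{l''}\ne0$ for distinct $l',l''\notin I'\cup I''$. Then the columns $I'\cup\{l'\}$ and $I''\cup\{l''\}$ show that $R\cup\{k\}$ is doubly independent, which is impossible. Hence one of $a',a''$ has at most one non-zero coordinate outside $I'\cup I''$. Both are congruent to $a_k$ modulo $U$, and (2) follows.
\end{proof}

\subsection{The corank modulo three}

\begin{lemma}\label{l: corank}
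Let $Y$ be an $h\times t$ random sign matrix with $t\ge2$ and $h\ge20t$. Then for every $j\ge0$,
\[
 \P(\dim\ker_3Y=j)\le2^{t+1}(3t)^j\,2^{-jh}.
\]
\end{lemma}

\begin{proof}
We count the $j$-dimensional subspaces $W$ to which Lemma \ref{l: structure} assigns a given $m$. There are at most $2^t$ choices of $P$ and at most $27^{m(t-j)}$ choices of $U$. After that, there are at most $27^m\cdot3t$ choices of each $a_i$. The total is at most $2^t\,27^{mt}(3t)^j$. The rows of $Y$ are independent, so
\[
 \P(\dim\ker_3Y=j)\le\sum_W\P(y\perp W)^h
 \le2^t(3t)^j2^{-jh}\sum_{m\ge0}\big(27^t(5/6)^h\big)^m.
\]
Since $27\,(5/6)^{20}<0.705$, the ratio of the geometric series is less than $1/2$.
\end{proof}

\subsection{Kernels containing a high vector}

If the corank is small, a high vector in the kernel imposes an additional restriction on every row.

\begin{lemma}\label{l: high}
Let $L\subset\Z_q^t$ be a subgroup which contains a high vector, and assume that $j=\dim W(L)<t/3$. Then
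\[
 \P(y\perp L)\le2^{-j}\beta^{1/20},\qquad\text{where }\ \beta=\frac1M+\sqrt{\frac3t}.
\]
\end{lemma}

\begin{proof}
Let $\xi\in L$ be high, and apply Lemma \ref{l: structure} to $W=W(L)$. If $y\perp L$ modulo $q$, then $y\perp W$ modulo $3$ and $\pr\xi y=0$ in $\Z_q$.

Write $a_i=u_i+b_i$, where $u_i\in U$ and $b_i$ has at most one non-zero coordinate. Let $S\subset F$ be the set of coordinates on which all the $b_i$ vanish. Then $|S|\ge t-2j>t/3$.

Condition on $y_{F\setminus S}$. The solution $y_P$ of \eqref{e: system} is then determined by the linear functional $u\mapsto\pr u{y_F}$ on $U$, and there are at most $27^m$ such functionals. Consequently, the equation $\pr\xi y=0$ forces $\sum_{l\in S}\xi_ly_l$ into a set of at most $27^m$ values, which depends only on $y_{F\setminus S}$. By Lemma \ref{l: LO} with $D=r=1$, this happens with probability at most $27^m\beta$. Given $y_F$, the system \eqref{e: system} holds with probability at most $2^{-j}$. Together with Lemma \ref{l: structure}(1), this yields
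\[
 2^j\,\P(y\perp L)\le\min\big((5/6)^m,\ 27^m\beta\big)
 \le\big(27\,(5/6)^{19}\big)^{m/20}\beta^{1/20}.
\]
It remains to note that $27\,(5/6)^{19}<1$.
\end{proof}

We can now estimate the quantity $\Sigma_q$ of Section \ref{s: chaining}.

\begin{proposition}\label{p: sigma}
There are absolute constants $M$ and $C_0$ with the following property. Let $X$ be a random sign vector in $\R^n$, and let $t\in[n/50,n/45]$ be even. Then
\[
 \Sigma_q\le40^{-n}\qquad\text{whenever}\quad M<q\le\frac{2^n}{C_0n}.
\]
\end{proposition}

\begin{proof}
Let $Y$ be the $n\times t$ matrix with columns $X_1\etc X_t$, and put $J=\dim\ker_3Y$. By \eqref{e: size},
\[
 \Sigma_q\le\E\,q^J\mathbf 1_{\{J\ge t/3\}}
 +\E\,q^J\mathbf 1_{\{J<t/3,\ \ker_qY\text{ contains a high vector}\}}.
\]
Note that $3tq2^{-n}\le1/C_0$. By Lemma \ref{l: corank}, the first term is at most
\[
 2^{t+1}\sum_{j\ge t/3}(3tq2^{-n})^j\le2^{t+2}C_0^{-t/3}.
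\]
Since $t\ge n/50$, this is less than $\frac1240^{-n}$ if $C_0$ is large enough.

For the second term put $h=\lfloor n/2\rfloor\ge20t$, and let $Y'$ consist of the first $h$ rows of $Y$. Some $h$ rows of $Y$ generate the same subgroup of $\Z_q^t$ as all the rows, and so they have the same kernel. Hence, for any subgroup $L$,
\[
 \P(\ker_qY=L)\le2^n\,\P(\ker_qY'=L)\,\P(y\perp L)^{n-h}.
\]
Sum this over all $L$ which contain a high vector and have $\dim W(L)=j<t/3$. Applying Lemma \ref{l: high} and then Lemma \ref{l: corank}, we bound the second term by
\begin{align*}
 &\sum_{j<t/3}q^j\,2^n\big(2^{-j}\beta^{1/20}\big)^{n-h}\,\P(\dim\ker_3Y'=j)\\
 &\qquad\le2^{n+t+1}\beta^{(n-h)/20}\sum_{j\ge0}(3tq2^{-n})^j
 \le2^{n+t+2}\beta^{n/40}.
\end{align*}
For large $n$ we have $\beta\le2/M$. Choose $M$ so that $(2/M)^{1/40}\le1/200$. Then the second term is also less than $\frac1240^{-n}$.
\end{proof}

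\section{Singularity of sign matrices}\label{s: sign}

Let $X_1\etc X_n$ be the columns of an $n\times n$ random sign matrix $A$. Call a primitive vector $v\in\Z^n$ \emph{spread} if it is not sparse modulo $3$, that is, if more than $n/100$ of its coordinates are not divisible by $3$.

\begin{proposition}\label{p: normal}
With probability at least $1-0.45^n$, every spread vector $v$ orthogonal to $X_1\etc X_{n-1}$ satisfies $\rho(v)\le9C_0n2^{-n}$.
\end{proposition}

\begin{proof}
Take $M$, $C_0$ and $t$ from Proposition \ref{p: sigma}. If $\xi\in\Z_M$ is non-zero and $3\nmid v_i$, then $|\cos(2\pi\xi v_i/M)|\le\cos(\pi/M)$. Therefore a spread vector satisfies
\[
 M\rho_M(v)=\sum_{\xi\in\Z_M}\prod_{i=1}^n\cos\frac{2\pi\xi v_i}M
 \le1+M\Big(\cos\frac\pi M\Big)^{n/100}\le2 .
\]
Let $Q$ be the largest power of $3$ not exceeding $2^n/(C_0n)$. Then $3/Q\le9C_0n2^{-n}$. By Propositions \ref{p: chaining} and \ref{p: sigma}, the assertion fails with probability at most $2^n9^n40^{-n}=0.45^n$.
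\end{proof}

Fix a primitive vector $v^*$ orthogonal to $X_1\etc X_{n-1}$, chosen as a function of these vectors only.

\begin{proof}[Proof of Theorem \ref{t: span}]
By Lemma \ref{l: sparse}, $v^*$ is spread with probability $1-O(n^22^{-n})$. The span of $X_1\etc X_{n-1}$ is orthogonal to $v^*$, so it contains at most $2^n\rho(v^*)$ sign vectors. Apply Proposition \ref{p: normal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: sign}]
Consider the $2n(n-1)$ events that a given pair of rows, or of columns, is equal, or is opposite. Each has probability $2^{-n}$, and any two of them occur together with probability $O(4^{-n})$. By Bonferroni's inequality,
\[
 P_n\ge2n(n-1)2^{-n}-O(n^44^{-n}).
\]

For the upper bound, let $\mathcal G$ be the event that neither $\ker_3A$ nor $\ker_3A^T$ contains a sparse vector. By Lemma \ref{l: sparse},
\[
 \P(\mathcal G^c)\le2n(n-1)2^{-n}+2\cdot0.41^n .
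\]
Suppose that $\mathcal G$ occurs and $A$ is singular. A primitive vector in the kernel of $A$ is then spread, so more than $n/100$ columns lie in the span of the remaining ones. Since $\mathcal G$ is invariant under permutations of the columns, Markov's inequality gives
\[
 \P(\mathcal G,\ \det A=0)\le100\,\P\big(\mathcal G,\ X_n\in\Span(X_1\etc X_{n-1})\big).
\]
On the event on the right, $A^Tv^*=0$, and hence $v^*$ is spread. As $v^*$ is independent of $X_n$, Proposition \ref{p: normal} bounds the probability of this event by
\[
 \E\,\rho(v^*)\mathbf 1_{\{v^*\text{ is spread}\}}\le9C_0n2^{-n}+0.45^n .
\]
Altogether, $P_n\le2n(n-1)2^{-n}+O(n2^{-n})$.
\end{proof}

\section{Singularity of row products}\label{s: row}

Fix $K\ge2$. The columns of $\D^{(K)}$ are independent copies of
\[
 X=(x^S)_{|S|\le K}\in\Z^N,\qquad x^S=\prod_{i\in S}x(i),
\]
where $x\in\{-1,1\}^d$ is a random sign vector. We apply Proposition \ref{p: chaining} to this $X$, with
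\[
 t=2\lceil N/\sqrt d\,\rceil=o(N).
\]
Denote by $x_l$ the sign vector which generates $X_l$. Put $N_i=\binom i{\le K}$ and $D_i=\binom i{\le K-1}$, so that $N_{i+1}-N_i=D_i$.

The following lemma is known; see Keevash and Sudakov \cite{KS}. We include the short proof.

\begin{lemma}\label{l: closure}
Let $Z\subset\{-1,1\}^i$ have at least $2^s$ elements. Then the vectors $(x^S)_{|S|\le r}$, $x\in Z$, have rank at least $\binom s{\le r}$ over $\F_3$.
\end{lemma}

\begin{proof}
Order the multilinear monomials by degree, and then lexicographically. Call $S$ standard if $x^S$, as a function on $Z$, is not a combination of smaller monomials. There are $|Z|$ standard sets, they are closed under taking subsets, and the rank equals the number of those with $|S|\le r$. If the rank were less than $\binom s{\le r}$, then for some $k\le r$ there would be fewer than $\binom sk$ standard sets of size $k$. By the Kruskal--Katona theorem, there would be at most $\binom s{k'}$ of each size $k'>r$. This would give $|Z|<2^s$.
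\end{proof}

Next we expose the rows of $\D$ one at a time. Each new row has to satisfy many linear equations.

\begin{lemma}\label{l: rows}
For each $\eta\in(0,1/2]$ there is an event $\mathcal R$ with $\P(\mathcal R^c)\le\exp(-c_\eta N\sqrt d)$ such that the following holds. Let $\xi_1\etc\xi_t\in\Z_q$ have order at least $M\ge3$, and let $\eta d\le k\le d$. Then, conditionally on the first $k$ coordinates of $x_1\etc x_t$,
\[
 \P\Big(\mathcal R,\ \sum_{l=1}^t\xi_lX_l\equiv0\bmod q\Big)
 \le\Big(\frac1M+o(1)\Big)^{(1-\eta)(N-N_k)},
\]
where $o(1)$ depends only on $d$ and $K$.
\end{lemma}

\begin{proof}
Let $u=\lfloor t/(2D_d)\rfloor$, which tends to infinity. For $i\ge\eta d$ define
\[
 w_l=(x_l^S)_{S\subset\{1\etc i\},\ |S|\le K-1}\in\Z^{D_i}.
\]
Let $\mathcal R_i$ be the event that $w_1\etc w_t$ contain $u$ disjoint groups, each consisting of at least $(1-\eta)D_i$ vectors independent modulo $3$. Put $\mathcal R=\bigcap_{i\ge\eta d}\mathcal R_i$.

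For $s=\lfloor(1-\eta/(2K))i\rfloor$ we have $\binom s{\le K-1}\ge(1-\eta)D_i$. By Lemma \ref{l: closure}, a fixed subspace of dimension less than $(1-\eta)D_i$ contains $w_l$ with probability at most $2^{s-i}\le2^{-\eta^2d/(2K)}$. Build the groups greedily, rejecting a vector when it lies in the span of the current incomplete group. If $\mathcal R_i$ fails, then at least $t/2$ vectors are rejected. Thus
\[
 \P(\mathcal R_i^c)\le2^t\,2^{-\eta^2dt/(4K)},
\]
and the bound on $\P(\mathcal R^c)$ follows.

The congruence in the lemma includes, for each $i\ge k$, the equations
\[
 \sum_{l=1}^tx_l(i+1)\,\xi_lw_l\equiv0\bmod q.
\]
The event $\mathcal R_i$ depends only on the first $i$ coordinates. Conditionally on them, and on $\mathcal R_i$, these equations hold with probability at most $(1/M+1/\sqrt u)^{(1-\eta)D_i}$ by Lemma \ref{l: LO}. Multiply these bounds over $i=k\etc d-1$.
\end{proof}

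\begin{proof}[Proof of Theorem \ref{t: row}]
The first two columns of $\D$ coincide with probability $2^{-d}$, which gives the lower bound. For the upper bound fix $\e\in(0,1/5)$, and let $Q$ be the largest power of $3$ not exceeding $2^{(1-4\e)d}$. The constant $M=M(\e)$ will be chosen in the first step.

\smallskip
\emph{Step 1. Large moduli.} Put $k=\lceil(1-\e)d\rceil$. Let $X_l'$ be the part of $X_l$ formed by the monomials in the first $k$ variables, and let $J$ be the number of $l\le t$ for which $X_l'$ lies in the $\F_3$-span of $X_1'\etc X_{l-1}'$. Since $t<\binom{\lfloor\e d\rfloor}{\le K}$, Lemma \ref{l: closure} shows that each of these events has conditional probability at most $2^{-(1-2\e)d}$. For $q\le Q$ we have $q^{1+\e}\le2^{(1-3\e)d}$, and therefore
\[
 \E\,q^{(1+\e)J}\le(1+2^{-\e d})^t\le2 .
\]

By \eqref{e: size}, at most $q^J$ vectors $\xi\in\Z_q^t$ satisfy $\sum_l\xi_lX_l'\equiv0$, and they are determined by the first $k$ coordinates. Apply Lemma \ref{l: rows} with $\eta=1/2$ to those which are high, noting that $N-N_k\ge\e N/2$. On $\mathcal R^c$ use H\"older's inequality. This gives
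\[
 \Sigma_q\le2(2/M)^{\e N/4}+2\,\P(\mathcal R^c)^{\e/(1+\e)}\le20^{-N},
\]
provided that $M$ is large enough.

\smallskip
\emph{Step 2. Small moduli.} For $3\le q\le M$ and $v\in\Z_q^N$ put $\varphi_q(v)=\E\,e_q(\pr vX)$. Then
\[
 q^{-N}\sum_{v\in\Z_q^N}|\varphi_q(v)|^t=\P\Big(\sum_{l=1}^t(-1)^lX_l\equiv0\bmod q\Big).
\]
The coefficients $\pm1$ have order $q$. Apply Lemma \ref{l: rows} with $q$ in place of $M$ and with $k=\lceil\eta d\rceil$, so that $N_k\le\eta N$. As $\eta$ is arbitrary, the right-hand side is at most $q^{-N}e^{o(N)}$. Hence the set
\[
 \mathcal B_q=\{v\in\Z_q^N:\ |\varphi_q(v)|\ge1/M\}
\]
has at most $M^te^{o(N)}=e^{o(N)}$ elements.

Let $v$ be a primitive vector with $\rho_M(v)>2/M$. By Fourier inversion, there are $q$ with $3\le q\le M$ and a unit $a\in\Z_q$ such that $av\in\mathcal B_q$. So the reduction of $v$ modulo $3$ belongs to a fixed set of $e^{o(N)}$ non-zero vectors. A non-zero multilinear polynomial of degree at most $K$ over $\F_3$ vanishes at a random sign vector with probability at most $1-2^{-K}$. Consequently, such a vector $v$ is orthogonal to $X_1\etc X_{N-1}$ with total probability at most
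\[
 e^{o(N)}(1-2^{-K})^{N-1}\le e^{-cN},
\]
where $c=c(K)>0$.

\smallskip
\emph{Step 3. Conclusion.} Let $v^*$ be a primitive vector orthogonal to $X_1\etc X_{N-1}$ and depending on these vectors only. By Steps 1 and 2 and Proposition \ref{p: chaining}, $\rho(v^*)\le3/Q$ outside an event of probability $e^{-cN}+Q(9/20)^N$. This is $o(2^{-d})$, because $N\ge d^2/2$. In a singular matrix some column lies in the span of the others. Therefore
\[
 \P\big(\D^{(K)}\text{ is singular}\big)\le N\,\E\rho(v^*)\le10N\,2^{-(1-4\e)d}.
\]
Since $N\le(d+1)^K$ and $\e$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
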